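\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corA}{Corollary A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A phase transition for badly approximable numbers]{A Phase Transition for the Dimension of Badly Approximable Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D(t)$ be the Hausdorff dimension of the set of irrational numbers with Lagrange value at most $t$. Moreira proved that $D$ is continuous, and that it is a Cantor staircase up to the point $t_1=3.334384\dots$ where the Markov and Lagrange spectra reach dimension one. Lima and Moreira found a phase transition at the corresponding parameter for generic dynamical spectra, and predicted one in the classical case.

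We prove that the classical function $D$ changes its nature exactly at $t_1$: it is absolutely continuous on $[t_1,\infty)$. Thus the singular and absolutely continuous parts of its derivative lie on opposite sides of $t_1$, and each has mass $1/2$. We also show that $D$ has infinite right derivative at every integer $N\ge5$, so absolute continuity cannot be improved to a Lipschitz bound.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The classical spectra and badly approximable numbers}
The \textbf{Lagrange value} of an irrational number $\alpha$ is
$$k(\alpha)=\limsup_{q\to\infty}\frac1{q\,\operatorname{dist}(q\alpha,\Z)},$$
and the finite values of $k$ form the \textbf{Lagrange spectrum} $L$. Let $\sigma$ be the shift on two-sided sequences $\theta$ of positive integers, and put
$$f(\theta)=[\theta_0;\theta_1,\theta_2,\dots]+[0;\theta_{-1},\theta_{-2},\dots].$$
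By Perron's formula, $L$ consists of the finite numbers $\limsup_{j\to\infty}f(\sigma^j\theta)$. The finite numbers $\sup_{j\in\Z}f(\sigma^j\theta)$ form the \textbf{Markov spectrum} $M$. Both sets are closed. They are discrete below $3$ and contain Hall's ray $[4.5278\dots,\infty)$; see \cite{CF}.

This paper is about the \textbf{dimension function}
$$D(t)=HD\{\alpha:\ k(\alpha)\le t\},$$
where $HD$ is Hausdorff dimension. It is nondecreasing, and $1-D(t)\sim6/(\pi^2t)$ as $t\to\infty$ by Hensley's work \cite{He}. Moreira \cite{Mo} proved that $D$ is continuous, that it vanishes exactly for $t\le3$, and that
\begin{equation}\label{moreira}
HD(L\cap(-\infty,t))=HD(M\cap(-\infty,t))=\min\{1,2D(t)\}.
\end{equation}
The spectra therefore reach dimension one at
$$t_1=\min\{t:\ D(t)=1/2\}.$$
Matheus, Moreira, Pollicott and Vytnova \cite{MMPV} showed that $t_1=3.334384\dots$.

The function $D$ is constant on every gap of $L$, and $L\cap(-\infty,t_1)$ has Lebesgue measure zero by \eqref{moreira}. So $D$ is a Cantor staircase up to $t_1$, as Moreira observed in answer to a problem of Bugeaud \cite{Bu}. This argument says nothing beyond $t_1$, and on Hall's ray there are no gaps at all.

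\medskip
\textbf{Question 1.} Is $D$ still singular to the right of $t_1$? If not, where does its absolutely continuous part begin, and does a singular part survive?

\subsection{Phase transitions from the dynamical point of view}
The function $D$ measures the size of
$$\Sigma_t=\{\theta:\ f(\sigma^j\theta)\le t\text{ for all }j\in\Z\},$$
the set of orbits that avoid the hole $\{f>t\}$. For expanding circle maps with a growing interval as hole, the analogous function is a devil's staircase throughout its range \cite{Ur,CT}. Related results for escape rates are in \cite{DW}. Our hole depends on both the past and the future of the orbit, and this leaves room for different behaviour.

Lima and Moreira \cite{LM} replaced the shift by a surface horseshoe and $f$ by a smooth function. For generic conservative systems they proved that both spectra pass from zero measure to nonempty interior when the set of surviving orbits reaches dimension one. They conjectured that the classical spectra do the same at $t_1$. Their proof perturbs the dynamics, which is not possible in the classical setting.

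Recently, Algom, Rodriguez Hertz and Wang \cite{ARW} proved absolute continuity for convolutions of self-conformal measures of total dimension greater than one, under a nonlinearity hypothesis. This gives positive measure for the corresponding sums of Cantor sets; see also \cite{JS} for self-similar projections. Those theorems concern a fixed measure. Question 1 concerns a family of measures depending on $t$, each observed only at the edge $f=t$ of its own support. A statement valid almost everywhere for each member of the family gives no information there.

Our main result answers Question 1.

\begin{thmA}
The function $D$ is singular on $(-\infty,t_1]$ and absolutely continuous on $[t_1,\infty)$.
\end{thmA}

The first half is Moreira's observation. The second half is new, to our knowledge even on Hall's ray.

\begin{corA}
For $t\ge t_1$ we have $D(t)=\frac12+\int_{t_1}^tD'$. The singular and absolutely continuous parts of the measure $dD$ both have mass $1/2$. If $D$ is not constant on an interval $I\subset[t_1,\infty)$, then $0<D'<\infty$ on a subset of $L\cap I$ of positive Lebesgue measure.
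\end{corA}

The last assertion applies, for instance, to $I=[t_1,\sqrt{12}]$. We do not show that $L$ contains intervals near $t_1$, so the conjecture of \cite{LM} is not settled here.

The next theorem shows that $D$ is not Lipschitz, even far inside Hall's ray. Recall that $D(t)<1$ for every $t$.

\begin{thmB}
For every integer $N\ge5$ there is $c>0$ such that, for all small $h>0$,
$$D(N+h)-D(N)\ge c\,\frac{h^{D(N)}}{\log(1/h)}.$$
In particular, the right derivative of $D$ at $N$ is $+\infty$.
\end{thmB}

The proof of Theorem A has two parts. We first construct invariant measures $\mu_t$ on $\Sigma_t$ that control the increments of $D$. They increase with $t$ up to a factor very close to $1$ (Proposition \ref{compare}), which allows us to freeze the parameter on short intervals. We then show that the images $f_*\mu_t$ are smooth, uniformly in $t$ and with a rate (Proposition \ref{smooth}). The rate pays for the number of frozen parameters.

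The first part is in the spirit of Young towers \cite{Yo} and of the good positions in \cite{Mo}. The second combines Kaufman's proof of Marstrand's theorem (see \cite{Ma}) with equidistribution of relative scales. That combination goes back to Moreira and Yoccoz \cite{MY} and Hochman and Shmerkin \cite{HS}, and our estimate is of the same kind as the results of \cite{ARW}. We obtain the equidistribution from an elementary form of Dolgopyat's cancellation \cite{Do}.

\subsection{Organization of the article}
In Section 2 we cut the sequences of $\Sigma_t$ into pieces that can be concatenated freely. In Section 3 we construct the measures $\mu_t$ and compare them. Section 4 contains the smoothness estimate. Theorem A is proved in Section 5, and Theorem B in Section 6.

\section{Zones and clean places}

\subsection{Continued fractions}
A \textbf{word} is a finite string $w$ of positive integers, called digits. We write $\ell(w)$ for its length and $w^*$ for its reversal. For $w=a_1\dots a_n$ and $y\in[0,1]$ let
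$$\gamma_w(y)=[0;a_1,\dots,a_{n-1},a_n+y]=\frac{p+p'y}{q+q'y},\qquad qp'-pq'=\pm1.$$
Put $q(w)=q$ and
$$|w|=q^{-2},\qquad x_w=q'/q=\gamma_{w^*}(0),\qquad Q_w(x,y)=q+px+q'y+p'xy.$$
We call $|w|$ the \textbf{size} of $w$. Multiplying the matrices of these maps gives
\begin{equation}\label{Q}
\begin{gathered}
q(uwv)=q(u)q(v)\,Q_w(x_u,x_{v^*}),\qquad Q_w(x,y)=Q_{w^*}(y,x),\\
Q_w(x,y)^{-2}=|\gamma_w'(y)|\,(1+x\gamma_w(y))^{-2}.
\end{gathered}
\end{equation}
On $[0,1]^2$ the function $Q_w/q(w)$ takes values in $[1,4]$ and has partial derivatives at most $2$. If all digits are at most $T$, then
\begin{equation}\label{size}
\tfrac14|u||v|\le|uv|\le|u||v|,\qquad (T+1)^{-2\ell(w)}\le|w|=|w^*|\le2^{1-\ell(w)}.
\end{equation}
The interval $\gamma_w([0,1])$ has length between $|w|/2$ and $|w|$.

Let $\W_t$ be the set of words occurring in $\Sigma_t$. It is invariant under reversal. We use the following form of Moreira's theorem.

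\begin{theorem}[{\cite[Theorem 1 and Section 4]{Mo}}]
The function $D$ is continuous and smaller than $1$. For $t>3$, the series $\sum_{w\in\W_t}|w|^s$ converges if $s>D(t)$ and diverges if $s<D(t)$.
\end{theorem}

\subsection{Zones}
Fix $t_*$ with $s_*=D(t_*)>1/2$, and an integer $T>t_*+1$. From now on $|t-t_*|<1$ and all digits are at most $T$.

The \textbf{dyadic intervals of generation $r$} are the intervals $(i2^{-r},(i+1)2^{-r}]$ with $i\in\Z$. We denote the one containing $t$ by $(\underline t(r),\overline t(r)]$. The \textbf{value} of a position $j$ in $\theta$ is $f(\sigma^j\theta)$.

\begin{definition}
The \textbf{$t$-radius} $\rho_j$ of a position $j$ of $\theta$ is the least $r\ge1$ such that $f(\sigma^j\theta')\le\underline t(r)$ for every $\theta'$ that agrees with $\theta$ on $[j-r,j+r]$. If there is no such $r$, then $\rho_j=\infty$. The \textbf{zone} of $j$ is $[j-\rho_j,j+\rho_j]$.
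\end{definition}

A finite radius is determined by the digits in the zone. Two sequences that agree on $[j-r,j+r]$ have values at $j$ within $4\cdot2^{-r}$ of each other. Hence:
\begin{enumerate}
\item[(Z1)] If $\rho_j<\infty$, the value of $j$ is less than $t$. If the value is at most $t-\delta$, then $\rho_j$ is bounded in terms of $\delta>0$.
\item[(Z2)] If $1\le r<\rho_j<\infty$, the value of $j$ lies in $[t-5\cdot2^{-r},t)$.
\item[(Z3)] The radius is nonincreasing in $t$, and $\min\{\rho_j,k+1\}$ is constant as $t$ ranges over a dyadic interval of generation $k$.
\end{enumerate}

Given an integer $R$, call $w\in\W_t$ \textbf{crowded} if at least half of its positions lie in zones of radius greater than $R$ that are contained in $w$.

\begin{lemma}\label{crowded}
There are $\eta_0,\kappa,C>0$, an integer $R$ and an open interval $U\ni t_*$, with $|D-s_*|\le\eta_0/2$ on $U$, such that for all $t\in U$ and $n\ge1$
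$$\sum_{w\text{ crowded},\ \ell(w)=n}|w|^{s_*-\eta_0}\le Ce^{-\kappa n}.$$
\end{lemma}

\begin{proof}
Let $b=\log2/(2\log(T+1))$. Choose $\eta_0$ with $s_*-\eta_0>1/2$ and $(T+1)^{4\eta_0}\le2^{b/200}$. Choose $U$ so that $|D-s_*|\le\eta_0/2$ on its closure. By \eqref{size} there is $C_1\ge1$ such that, for $t\in U$ and $m\ge0$,
\begin{equation}\label{free}
\sum_{u\in\W_t,\ \ell(u)=m}|u|^{s_*-\eta_0}\le(T+1)^{4\eta_0m}\sum_{u\in\W_t}|u|^{s_*+\eta_0}\le C_12^{bm/200}.
\end{equation}

In a crowded word of length $n$, Vitali's lemma gives disjoint zones of radius greater than $R$ covering at least $n/6$ positions. There are at most $n/(2R)$ of them. The number of ways to place them is therefore at most $e^{\eps(R)n}$, where $\eps(R)\to0$ as $R\to\infty$. Fix a placement.

Consider one of these zones, with centre $j$ and radius $\rho$. By (Z2), the digits $\theta_{j-\rho},\dots,\theta_j$ confine $[0;\theta_{j+1},\dots]$ to an interval of length $12\cdot2^{-\rho}$. Let $m=\lfloor b\rho\rfloor$. The intervals $\gamma_u([0,1])$ with $\ell(u)=m$ have disjoint interiors and length at least $2^{-\rho}/2$. So the preceding digits leave at most $26$ possibilities for $\theta_{j+1}\dots\theta_{j+m}$. Call this a forced stretch.

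For large $R$ the forced stretches have total length at least $bn/36$. Sum over the word from left to right, using \eqref{size}. A forced stretch of length $m$ contributes at most $26\cdot2^{(1-m)/2}$, and the stretches between them are bounded by \eqref{free}. The total over all placements is at most
$$e^{\eps(R)n}(40C_1)^{n/R+1}\,2^{bn/200-bn/72}.$$
This decays exponentially when $R$ is large.
\end{proof}

We fix $\eta_0$, $R$ and $U$ as in the lemma, and take $t\in U$.

\subsection{Paths and loops}
A \textbf{block} is a word $S=S^-S^+$ with $\ell(S^-)=\ell(S^+)=R$.

\begin{definition}
A \textbf{$t$-path} of length $\ell\ge1$ is a word $\theta_{-R}\dots\theta_{\ell+R-1}$ that contains the zones of the positions $0,\dots,\ell-1$. It goes from the block formed by its first $2R$ digits to the block formed by its last $2R$ digits. Its \textbf{core} is $\theta_0\dots\theta_{\ell-1}$, and its size is the size of its core.
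\end{definition}

Consecutive paths are concatenated by superposing their common block, and the result is a path. Call the gap between positions $p-1$ and $p$ the \textbf{place} $p$. Its block is $\theta_{p-R}\dots\theta_{p+R-1}$. The place is \textbf{clean} if
$$j+\rho_j\le p+R-1\ \text{ for all }j<p,\qquad j-\rho_j\ge p-R\ \text{ for all }j\ge p.$$
In a path, $j$ runs over the core. A path splits into two paths exactly at its interior clean places. Hence every path is, in a unique way, a concatenation of \textbf{edges}, that is, of paths with no interior clean place.

If $p$ is not clean, then $p-1$ and $p$ lie in a zone of radius greater than $R$. So an edge of length at least $2R$ that belongs to $\W_t$ is crowded, and
\begin{equation}\label{edges}
\sum_{e\in\W_t\text{ an edge of length }\ell}|e|^{s_*-\eta_0}\le Ce^{-\kappa\ell}.
\end{equation}
From (Z3) we also get:
\begin{enumerate}
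\item[(Z4)] The paths of length at most $k-R$, and their clean places, are the same for all $t$ in a dyadic interval of generation $k$.
\end{enumerate}

A \textbf{loop} at $S$ is a path from $S$ to $S$; we identify it with its core. The loops at $S$ form a semigroup $G_t(S)$, which increases with $t$. It is freely generated by the set $\A_t(S)$ of \textbf{returns}, the loops with no interior clean place whose block is $S$. By (Z1), every two-sided concatenation of returns lies in $\Sigma_t$. Its junctions, called \textbf{cuts}, are exactly its clean places with block $S$. Define
$$D_S(t)=\inf\Big\{s\ge0:\ \sum_{w\in G_t(S)}|w|^s<\infty\Big\}.$$

\begin{lemma}\label{max}
For $t\in U$ we have $D(t)=\max_SD_S(t)$.
\end{lemma}

\begin{proof}
Since $G_t(S)\subset\W_t$, we have $D_S\le D$. Conversely, let $s>s_*-\eta_0$ exceed every $D_S(t)$, and let $t'<t$. By (Z1), the $t$-radii of sequences in $\Sigma_{t'}$ are uniformly bounded.

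Take $w\in\W_{t'}$ inside such a sequence, and split it at its first and last clean places. The two outer pieces (or all of $w$, if there is no clean place) are crowded unless their length is bounded. The middle piece is the core of a path. Remove from this path the longest initial loop, then one edge, and repeat. No block is used twice as the base of a loop, so the path consists of a bounded number of loops and edges.

By Lemma \ref{crowded}, \eqref{edges} and \eqref{size}, the series $\sum_{w\in\W_{t'}}|w|^s$ converges. Thus $D(t')\le s$, and $D(t)\le s$ by continuity. Since $D(t)>s_*-\eta_0$, the lemma follows.
\end{proof}

\section{Stability of the Gibbs measures}

Call $t_0\in U$ \textbf{regular} if it is not a dyadic rational, every $D_S$ is continuous at $t_0$, and the set of pairs of blocks joined by a $t$-path is constant for $t$ near $t_0$. By monotonicity, all but countably many points of $U$ are regular.

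In this section and the next we fix a regular $t_0$ and a block $S$ with
$$D_S(t_0)=D(t_0)=:s_0>1/2.$$
We write $G_t$, $\A_t$ and $s(t)$ for $G_t(S)$, $\A_t(S)$ and $D_S(t)$. The parameter $t$ ranges over a dyadic interval $I_0\ni t_0$, which we shrink finitely many times. The positive constants $C,c,\kappa$ do not depend on $t\in I_0$ and may change from line to line.

\subsection{Exponential tails}

\begin{lemma}\label{tails}
There is $\eta>0$ such that $\sum_{a\in\A_t}|a|^{s_0-2\eta}\le C$ for all $t\in I_0$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the set of blocks joined to $S$ by paths in both directions. It does not depend on $t\in I_0$. Every edge between blocks of $\mathcal C$ lies on a loop, so it belongs to $\W_t$ and \eqref{edges} applies. Let $Y_m(t,s)$ be the sum of $|w|^s$ over the paths made of $m$ edges whose $m+1$ vertices all lie in $\mathcal C\setminus\{S\}$.

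Take first $t=t_0$. The sum of $|w|^{s_0}$ over the loops at $S$ with $m$ edges is at most $4$. Otherwise the sum would exceed $4$ at some exponent $s\in(s_0,1)$, and by \eqref{size} the concatenations of these loops would give $D_S(t_0)\ge s$.

For each block of $\mathcal C$, fix a path to $S$ and a path from $S$. Take a path counted by $Y_m$ and one of its vertices. Using the fixed paths, insert a detour through $S$ at that vertex and join both ends to $S$. We obtain a loop at $S$ of comparable size, with $m+O(1)$ edges. Each loop arises $O(1)$ times: after the initial fixed path is removed, the first visit to $S$ locates the detour. Hence $mY_m(t_0,s_0)\le C$.

Fix $m$ with $Y_m(t_0,s_0)<1/2$. By (Z4) and \eqref{edges}, $Y_m$ is continuous at $(t_0,s_0)$. So $Y_m(t,s_0-2\eta)\le3/4$ on $I_0$, if $\eta$ and $I_0$ are small. Since $Y_{i+j}\le Y_iY_j$, the sequence $Y_i(t,s_0-2\eta)$ decays exponentially, uniformly in $t$. A return consists of at most two edges and possibly one path counted by some $Y_i$, so the lemma follows.
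\end{proof}

We may assume $|s(t)-s_0|<\eta$ on $I_0$. For $s\ge s_0-\eta$ the lemma gives
\begin{equation}\label{tail}
\sum_{a\in\A_t,\ |a|\le\delta}|a|^s\le C\delta^\eta,\qquad\sum_{a\in\A_t,\ \ell(a)>k}\ell(a)|a|^s\le Ce^{-\kappa k}.
\end{equation}

\subsection{The measures}
Consider the operator
$$\mathcal L_{t,s}\varphi(y)=\sum_{a\in\A_t}|\gamma_a'(y)|^s\varphi(\gamma_a(y))$$
on Lipschitz functions on $[0,1]$. The branches have uniformly bounded distortion, and any composition of two of them contracts by a factor at most $1/4$. So the Ruelle--Perron--Frobenius theorem applies (see \cite[Chapter 2]{MU}, or the cone argument of \cite{Li}). It gives a simple eigenvalue $\Lambda(t,s)>0$, with a positive eigenfunction and a probability eigenmeasure, such that the rest of the spectrum lies in a smaller disc.

We have $\sum_{w\in\A_t^m}|w|^s\asymp\Lambda(t,s)^m$. Therefore $\Lambda(t,s(t))=1$, and $\Lambda(t,s+\eps)\le2^{-\eps}\Lambda(t,s)$. Let $\nu_t^+$ be the eigenmeasure for $s=s(t)$. The reversed returns have the same sizes, so they give the same $\Lambda$ and an eigenmeasure $\nu_t^-$.

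Suppose $t,t'\in I_0$ lie in the same dyadic interval of generation $k$. By (Z4) and \eqref{tail}, $\|\mathcal L_{t,s}-\mathcal L_{t',s}\|\le Ce^{-\kappa k}$ for $s$ near $s_0$. The operators also depend smoothly on $s$. Near $\mathcal L_{t_0,s_0}$, the isolated simple eigenvalue and its spectral projection are Lipschitz functions of the operator \cite{Ka}. Hence
\begin{equation}\label{stable}
|s(t)-s(t')|\le Ce^{-\kappa k},\qquad\Big|\int\varphi\,d\nu_t^\pm-\int\varphi\,d\nu_{t'}^\pm\Big|\le Ce^{-\kappa k}\|\varphi\|_{\rm Lip}.
\end{equation}

From now on $s=s(t)$. We regard $\nu_t^+$ also as a measure on sequences of returns extending to the right: those beginning with $w$ have mass $\int|\gamma_w'|^sd\nu_t^+$. The continued fraction $y\in[0,1]$ formed by the digits of such a sequence then has law $\nu_t^+$. In the same way $\nu_t^-$ is a measure on sequences extending to the left, with continued fraction $x$ read leftwards. On $\A_t^\Z$ define the probability measure
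$$dP_t=c_t(1+xy)^{-2s}\,d\nu_t^-\,d\nu_t^+.$$
Let $w\in G_t$. By \eqref{Q}, the event that the returns just after the origin spell $w$, and the event that those just before it spell $w$, both have probability
\begin{equation}\label{cyl}
P_t[w]=c_t\iint Q_w(x,y)^{-2s}\,d\nu_t^-(x)\,d\nu_t^+(y)\asymp|w|^s.
\end{equation}
Given either event, the sequences on the two sides of $w$ have density proportional to $Q_w^{-2s}$ with respect to $\nu_t^-\times\nu_t^+$. In particular $P_t$ is shift invariant. It also has the \textbf{Gibbs property}: given any string of consecutive returns, the following (or preceding) returns spell $w$ with probability $\asymp|w|^s$.

Finally, let $\theta$ be the digit sequence of $(a_i)\in\A_t^\Z$, with $a_0$ starting at position $0$, and put
$$\mu_t=\int\sum_{j=0}^{\ell(a_0)-1}\delta_{\sigma^j\theta}\ dP_t.$$
This is a $\sigma$-invariant measure on $\Sigma_t$ of total mass $\asymp1$. For $w\in G_t$, the event that $i$ and $i+\ell(w)$ are cuts enclosing $w$ has measure $P_t[w]$.

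\begin{lemma}\label{overshoot}
Let $b$ be a word with $|b|>\delta$. Append random returns to $b$, each return $a$ having conditional probability at most $C|a|^s$, until the size is at most $\delta$. The final size is less than $\delta/K$ with probability $O(K^{-\eta})$.
\end{lemma}

\begin{proof}
If the current size lies in $(2^i\delta,2^{i+1}\delta]$, the next return $a$ takes it below $\delta/K$ only if $|a|\le4\cdot2^{-i}/K$. By \eqref{tail} this has probability $O((2^iK)^{-\eta})$. By \eqref{size} each $i\ge0$ occurs at most twice. Sum over $i$.
\end{proof}

\begin{lemma}\label{energy}
There is $d\in(1/2,1)$ such that $\iint|y-y'|^{-d}\,d\nu_t^\pm(y)\,d\nu_t^\pm(y')\le C$ for $t\in I_0$.
\end{lemma}

\begin{proof}
We estimate the $\nu_t^+$-measure of the sequences whose digits begin with a word $v$ of length $n$. One of the first $n$ returns is longer than $Kn$ with probability at most $Cne^{-\kappa Kn}$. This is at most $C|v|$ if the constant $K$ is large.

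Otherwise the sequence begins with some $vu\in G_t$ with $\ell(u)\le Kn$. For $\eps>0$, these cases have total probability at most
$$C|v|^s\sum_{u\in\W_t,\ \ell(u)\le Kn}|u|^s\le C|v|^s(T+1)^{4\eps Kn}\sum_{u\in\W_t}|u|^{s+2\eps}.$$
Choose $\eps$ small. Then shrink $I_0$ so that $s(t)$ and $D(t)$ stay within $\eps/2$ of $s_0$; the last series is then uniformly bounded. Since $|v|\le2^{1-n}$, we get the bound $C|v|^{d'}$ with $d'\in(1/2,1)$.

The digits are bounded, so every interval of length $r$ has measure at most $Cr^{d'}$. Take $d\in(1/2,d')$. The proof for $\nu_t^-$ is the same.
\end{proof}

\begin{remark}\label{single}
Regularity was used only to let $t$ vary. Everything above holds for an arbitrary $t_0\in U$ if $I_0$ is replaced by $\{t_0\}$.
\end{remark}

\subsection{Dependence on the parameter}

\begin{proposition}\label{increment}
Let $I\subset I_0$ be a dyadic interval of generation $n$ with right endpoint $t$. For every $t'\in I$,
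$$s(t)-s(t')\le C\,\mu_t\{t-5\cdot2^{-n}\le f\le t\}.$$
\end{proposition}

\begin{proof}
Let $\A^\circ$ be the set of returns in $\A_t$ all of whose positions have radius at most $n$. By (Z3), $\A^\circ\subset G_{t'}$. Put $\delta=\sum_{a\in\A_t\setminus\A^\circ}|a|^s$. The returns in this sum have length greater than $n-R$, so $\delta$ is small. By (Z2), each contains a position with value in $[t-5\cdot2^{-n},t]$. Hence $\delta$ is at most a constant times the measure in the statement.

By the Gibbs property, $m$ consecutive returns all lie in $\A^\circ$ with probability at least $(1-C\delta)^m$. So for $\eps>0$
$$\sum_{w\in(\A^\circ)^m}|w|^{s-\eps}\ge c\,(1-C\delta)^m2^{\eps(m-1)}.$$
If $\eps$ exceeds a suitable constant times $\delta$, the sum over $m$ diverges. Thus $s(t')\ge s-\eps$.
\end{proof}

The next estimate is multiplicative, apart from an error that is exponentially small in $n$. This matters because we shall apply it to sets of very small measure.

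\begin{proposition}\label{compare}
Let $t\le t'$ in $I_0$ lie in the same dyadic interval of generation $k$, where $k$ is large, and let $n\le e^{\kappa k/2}$. If $0\le\Psi\le1$ depends only on $\theta_{-n},\dots,\theta_n$, then
$$\int\Psi\,d\mu_t\le(1+Cne^{-\kappa k})\int\Psi\,d\mu_{t'}+Ce^{-\kappa n}.$$
\end{proposition}

\begin{proof}
Given a concatenation of $t$-returns, let $i$ be its last cut with $i\le-n$, let $j$ be its first cut with $j>n$, and let $w\in G_t$ be the word between them. By \eqref{tail}, we have $i\ge-2n$ and $j\le2n$ outside a set of measure $Ce^{-\kappa n}$. We consider only triples $(i,j,w)$ satisfying these bounds. Each determines $\Psi$ and occurs with $\mu_t$-measure $P_t[w]$.

Since $G_t\subset G_{t'}$ and $\ell(w)\le4n$, formulas \eqref{stable} and \eqref{cyl} give
$$P_t[w]\le(1+Cne^{-\kappa k})P_{t'}[w].$$
Let $E(i,j,w)$ be the set of concatenations of $t'$-returns such that $i$ and $j$ are cuts enclosing $w$, and the $n$ returns before $i$ and the $n$ returns after $j$ all have length at most $k-R$. By the Gibbs property and \eqref{tail},
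$$\mu_{t'}(E(i,j,w))\ge(1-Cne^{-\kappa k})P_{t'}[w].$$
It remains to show that these sets are disjoint.

Suppose $\theta$ lies in $E(i,j,w)$ and in $E(i',j',w')$. Then $|i-i'|\le n$ and $|j-j'|\le n$. The word between $i$ and $i'$, and the word between $j$ and $j'$, therefore consist of $t'$-returns of length at most $k-R$. By (Z4) these are also $t$-returns. So the word from $\min\{i,i'\}$ to $\max\{j,j'\}$ belongs to $G_t$, and can be factored in $G_t$ with either $w$ or $w'$ as a factor.

By unique factorization, all four places $i,i',j,j'$ are cuts of its factorization into $t$-returns. If $j<j'$, then $j$ is a cut inside $w'$ with $j>n$, contrary to the choice of $j'$. The other cases are symmetric. Hence the two triples coincide.
\end{proof}

\section{Smoothness of the projected measures}

We first show that the sizes of long concatenations do not concentrate. This is where the nonlinearity of the Gauss map enters.

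\begin{lemma}\label{scales}
There is $\beta>0$ with the following property. Let $t\in I_0$, and let $\A$ be $\A_t$ or the set of reversed returns. For all words $b,b'$, all $N\ge1$ and every interval $J$ of length $|J|\ge e^{-\beta\sqrt N}$,
$$\sum_{u\in\A^N,\ \log|bub'|\in J}|u|^s\le C|J|.$$
\end{lemma}

\begin{proof}
We may assume that $N$ is large and $|J|\le1$. Give $\A^N$ the probability proportional to $|bub'|^s$, and put $X=\log|bub'|$. By \eqref{size}, a word $u$ has probability $\asymp|u|^s$, and given its first returns, the following ones spell $w$ with probability $\asymp|w|^s$. Esseen's inequality \cite{Es} states that
$$\mathbb P(X\in J)\le C|J|\int_{|\xi|\le1/|J|}|\mathbb Ee^{i\xi X}|\,d\xi.$$
So it suffices to prove
\begin{equation}\label{char}
|\mathbb Ee^{i\xi X}|\le Ce^{-c\sqrt N}\qquad\text{for }1\le|\xi|\le e^{\sqrt N/10},
\end{equation}
and then to take $\beta=\min\{c,1/10\}$.

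\emph{Active groups.} Since $s_0>0$, there are two distinct returns at $t_0$. By (Z4) we may assume that they are returns for every $t\in I_0$. Let $a,a'$ be the corresponding elements of $\A$, and put $\alpha_1=aa'$ and $\alpha_2=a'a$. These are different words of the same length.

Let $H=\lfloor\sqrt N\rfloor$, and divide the first $H^2$ returns of $u$ into $H$ consecutive groups of $H$ returns. In every group except the first, mark three consecutive pieces:
\begin{enumerate}
\item[(i)] a slot, formed by its first two returns;
\item[(ii)] the shortest string $W$ of subsequent returns with $|W|\le1/(4|\xi|)$;
\item[(iii)] a second slot, formed by the next two returns.
\end{enumerate}
By \eqref{size}, all three lie in the first half of the group. Call the group \textbf{active} if each slot contains $\alpha_1$ or $\alpha_2$ and $|W|\ge1/(K|\xi|)$.

If the constant $K$ is large, Lemma \ref{overshoot} shows that each of these groups is active with probability at least $c$, conditionally on the earlier groups. So there are at least $cH$ active groups, except with probability $Ce^{-cH}$.

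Exchanging $\alpha_1$ and $\alpha_2$ in the slots of active groups changes neither the marking nor the set of active groups. These exchanges partition $\A^N$ into classes. Fix a class with $m\ge cH$ active groups. It has $4^m$ elements; choose one of them, $u^0$.

\emph{Approximate independence.} For an active group $g$ and $i,j\in\{1,2\}$, let $X_g(i,j)$ be the change in $X$ when $\alpha_i$ and $\alpha_j$ are put in the slots of $g$ in $u^0$. By \eqref{Q}, changing the marked part of $g$ from a word $B$ to a word $B'$ changes $X$ by
$$2\log\frac{Q_B(x,y)}{Q_{B'}(x,y)},$$
where $x$ and $y$ are the continued fractions on the two sides of the marked part. This function is uniformly bounded and uniformly Lipschitz. The second halves of all groups are fixed, so changes in other groups move $x$ and $y$ by $O(2^{-H/2})$. Changing the groups one at a time, we find that on the class
$$X=X(u^0)+\sum_gX_g+O(H2^{-H/2}).$$
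The probabilities are proportional to $e^{sX}$. Hence the conditional expectation of $e^{i\xi X}$ on the class has modulus at most
\begin{equation}\label{product}
\prod_g\frac{\big|\sum e^{(s+i\xi)X_g}\big|}{\sum e^{sX_g}}+O(|\xi|H2^{-H/2}),
\end{equation}
where each sum runs over the four choices in the group $g$.

\emph{Cancellation in one group.} Let $x_i$ be the continued fraction to the left of $W$ when the first slot contains $\alpha_i$. Let $y_j$ be the one to its right when the second slot contains $\alpha_j$. By \eqref{Q}, the number $\Gamma=X_g(1,1)+X_g(2,2)-X_g(1,2)-X_g(2,1)$ satisfies
$$e^{-\Gamma/2}=\frac{Q_W(x_1,y_1)Q_W(x_2,y_2)}{Q_W(x_1,y_2)Q_W(x_2,y_1)}=1\pm\frac{(x_1-x_2)(y_1-y_2)}{Q_W(x_1,y_2)Q_W(x_2,y_1)}.$$
The words $\alpha_1,\alpha_2$ are distinct, have the same length, and have further digits bounded by $T$ on both sides. So $|x_1-x_2|\ge c$ and $|y_1-y_2|\ge c$. Therefore $c|W|\le|\Gamma|\le4|W|$, and so $c\le|\xi\Gamma|\le1$.

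Consequently the four phases $\xi X_g$ cannot all be close to one another modulo $2\pi$. The four weights $e^{sX_g}$ are comparable, so each factor in \eqref{product} is at most $1-c$. The error term in \eqref{product} is $O(e^{-\sqrt N/5})$. This proves \eqref{char}.
\end{proof}

Fix a smooth, compactly supported function $\psi\ge0$ with $\psi\ge1$ on $[-5,5]$. Put
$$\psi_n(x)=2^n\psi(2^nx),\qquad\Delta_n=\psi_{n+1}-\psi_n.$$

\begin{proposition}\label{smooth}
For all $t\in I_0$ and $n\ge1$, we have $\|f_*\mu_t*\Delta_n\|_{L^1(\R)}\le Ce^{-c\sqrt n}$.
\end{proposition}

\begin{proof}
We may assume that $n$ is large, and we omit the subscript $t$. With $d$ from Lemma \ref{energy}, fix $\eps>0$ such that $2d(1-\eps)>1$. Let $m=\lfloor\beta_1\sqrt n\rfloor$, where the small constant $\beta_1$ is chosen in Step 3. Since $\|\Delta_n\|_1=\|\Delta_0\|_1$, we may discard sets of measure $Ce^{-c\sqrt n}$.

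\emph{Step 1: decomposition.} Write the return containing position $0$ as $a=b^*\theta_0b'$. By \eqref{tail}, we may discard the case $|a|<2^{-n/2}$. Then $|b|,|b'|\ge2^{-n/2}$.

Read the returns to the left of $a$, reversed, until they form a word $u$ with $|bu|\le2^{m-n}$. Read those to the right until they form a word $v$ with $|b'v|\le2^{m-n}$. Put $V=bu$ and $V'=b'v$. By Lemma \ref{overshoot} we may assume that $2^n|V|$ and $2^n|V'|$ lie in
$$E=\{\lambda\in\R:\ 2^{(1-\eps)m}\le|\lambda|\le2^m\}.$$

Let $N\le n+1$ be the number of returns in $u$. We have $|u|\le2^{-n/3}$. By Lemma \ref{tails}, a string of $N$ returns has size at most $2^{-n/3}$ with probability at most $C^{N+1}2^{-\eta n/3}$. So we may also assume $N\ge c_1n$, for some constant $c_1>0$.

Condition on $a$, the position of $\theta_0$ in $a$, and $u$ and $v$. Let $x$ and $y$ be the continued fractions of the remaining sequences on the left and right. Then
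$$f=\theta_0+\gamma_V(x)+\gamma_{V'}(y)=\text{const}\pm|V|\frac{x}{1+x_Vx}\pm|V'|\frac{y}{1+x_{V'}y}.$$
The density of $(x,y)$ with respect to $\nu^-\times\nu^+$ is proportional to $Q_Z^{-2s}$, where $Z=V^*\theta_0V'$. From the definition of $Q_Z$,
$$Q_Z(x,y)/q(Z)=(1+x_Vx)(1+x_{V'}y)+O(2^{m-n}).$$

For $z\in[0,1]$, let $\nu_z^\pm$ be the image under $x\mapsto x/(1+zx)$ of the probability measure proportional to $(1+zx)^{-2s}d\nu^\pm(x)$. Write $\lambda\cdot\nu$ for the image of a measure $\nu$ under multiplication by $\lambda$, and define
$$\Phi(z,z',\lambda,\lambda')=\big\|(\lambda\cdot\nu_z^-)*(\lambda'\cdot\nu_{z'}^+)*\Delta_0\big\|_1.$$
After rescaling by $2^n$, we see that the conditional law of $f$, convolved with $\Delta_n$, has $L^1$ norm
\begin{equation}\label{piece}
\Phi(x_V,x_{V'},\pm2^n|V|,\pm2^n|V'|)+O(2^{m-n}).
\end{equation}
For $\lambda,\lambda'\in E$, the function $\Phi$ is Lipschitz in $z$ and in $\log|\lambda|$, with constant $C2^m$.

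\emph{Step 2: averaging over the scale.} By Lemma \ref{energy} and the Fourier formula for the energy \cite{Ma},
$$\int|\widehat{\nu_z^\pm}(\xi)|^2|\xi|^{d-1}\,d\xi\le C$$
uniformly in $z$. Since $\widehat{\Delta_0}(0)=0$, we also have $|\widehat{\Delta_0}(\xi)|^2\le C|\xi|^{2d-1}$. Apply Plancherel's formula and integrate first in $\lambda$:
\begin{align*}
\int_\R\big\|(\lambda\cdot\nu_z^-)*(\lambda'\cdot\nu_{z'}^+)*\Delta_0\big\|_2^2\,|\lambda|^{d-1}d\lambda
&\le C\int|\widehat{\Delta_0}(\xi)|^2\,|\widehat{\nu_{z'}^+}(\lambda'\xi)|^2\,|\xi|^{-d}\,d\xi\\
&\le C|\lambda'|^{-d}.
\end{align*}
For $\lambda,\lambda'\in E$, the convolution is supported in an interval of length $C2^m$. By the Cauchy--Schwarz inequality,
$$\int_E\Phi^2\,\frac{d\lambda}{|\lambda|}\le C2^{m-2d(1-\eps)m}.$$
A second application of that inequality gives
\begin{equation}\label{average}
\int_E\Phi(z,z',\lambda,\lambda')\,\frac{d\lambda}{|\lambda|}\le C2^{-cm}\qquad(z,z'\in[0,1],\ \lambda'\in E).
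\end{equation}

\emph{Step 3: summation.} Write $u=u_1u_2$, where $u_2$ consists of the last $3m$ returns of $u$. The data $(a,u,v)$, together with the position of $\theta_0$, have measure $\asymp|a|^s|u_1|^s|u_2|^s|v|^s$.

Fix $N$ and all of these data except $u_1$. Since $|x_V-x_{u_2}|\le2^{1-3m}$, we may replace $x_V$ by $x_{u_2}$ in \eqref{piece}, with error $O(2^{-2m})$. Now $u_1$ enters only through $|V|=|bu_1u_2|$ and a sign.

Divide the range of $\log|\lambda|$, for $\lambda\in E$, into intervals of length between $2^{-2m}$ and $2^{1-2m}$. On each of them $\Phi$ varies by $O(2^{-m})$. The word $u_1$ has at least $c_1n/2$ returns, so Lemma \ref{scales} applies to these intervals if $\beta_1$ is small. Together with \eqref{average}, it gives
$$\sum_{u_1}|u_1|^s\,\Phi\le C\int_E\Phi\,\frac{d\lambda}{|\lambda|}+Cm2^{-m}\le C2^{-cm}.$$

Finally, the sums of $\ell(a)|a|^s$ over $a$, of $|u_2|^s$ over $u_2$, and of $|v|^s$ over $v$ are bounded. For the last one, note that the possible words $v$ describe disjoint events. There are at most $n+1$ values of $N$. The total is therefore at most $Cn2^{-cm}$, which proves the proposition.
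\end{proof}

\section{Phase Transition Theorem for the dimension function}

We can now let the measure move with the point at which its density is evaluated.

\begin{proposition}\label{majorant}
In the setting of Section 3, there is $F\in L^1(I_0)$ such that, for all large $n$ and almost every $t\in I_0$,
$$\int\psi_n(t-f)\,d\mu_{\overline t(n)}\le F(t).$$
\end{proposition}

\begin{proof}
Let $k_n=\lceil n^{1/3}\rceil$, and take $n\ge n_0$ with $n_0$ large. Suppose that $\tau\le\tau'$ in $I_0$ lie in the same dyadic interval of generation $k_n$. We claim that for $i\in\{n,n+1\}$ and all $t$,
\begin{equation}\label{mono}
\int\psi_i(t-f)\,d\mu_\tau\le(1+\eps_n)\int\psi_i(t-f)\,d\mu_{\tau'}+C2^{-n},
\end{equation}
where $\eps_n=Cne^{-\kappa k_n}$. Indeed, $\psi_i(t-f)$ is bounded by $C2^n$. It is also within $C4^n2^{-Kn}$ of a nonnegative function of the digits in $[-Kn,Kn]$. So \eqref{mono} follows from Proposition \ref{compare}, applied with $Kn$ in place of $n$ for a large constant $K$.

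For $t\in I_0$ define
$$F_n(t)=\big(f_*\mu_{\overline t(k_n)}*\psi_n\big)(t),\qquad R_n(t)=\big|\big(f_*\mu_{\overline t(k_n)}*\Delta_n\big)(t)\big|.$$
The points $\overline t(k_{n+1})\le\overline t(k_n)$ lie in the same dyadic interval of generation $k_n$. So \eqref{mono} gives
$$F_{n+1}\le(1+\eps_n)(F_n+R_n)+C2^{-n}.$$
On $I_0$ the parameter $\overline t(k_n)$ takes at most $C2^{k_n}$ values. By Proposition \ref{smooth},
$$\int_{I_0}R_n\le C2^{k_n}e^{-c\sqrt n}.$$
These bounds are summable, and so are the $\eps_n$. Therefore
$$\sup_{n\ge n_0}F_n\le C\Big(F_{n_0}+\sum_{n\ge n_0}R_n+1\Big)\in L^1(I_0).$$
Finally, \eqref{mono} with $\tau=\overline t(n)$ and $\tau'=\overline t(k_n)$ bounds the integral in the statement by $C(F_n(t)+1)$.
\end{proof}

\begin{thmA}
The function $D$ is singular on $(-\infty,t_1]$ and absolutely continuous on $[t_1,\infty)$.
\end{thmA}

\begin{proof}
The measure $dD$ has no atoms and is supported on $L$. By \eqref{moreira}, the set $L\cap(-\infty,t_1]$ has Lebesgue measure zero. This gives the first assertion.

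The set $\{D=1/2\}$ has $dD$-measure zero. Every $t_*$ with $D(t_*)>1/2$ has a neighbourhood $U$ as in Section 2, and only countably many points of $U$ fail to be regular. So it suffices to show that $dD$ is absolutely continuous near each regular point $t_0\in U$.

Let $\mathcal S$ be the set of blocks with $D_S(t_0)=D(t_0)$. By Lemma \ref{max} and continuity at $t_0$, we have $D=\max_{S\in\mathcal S}D_S$ on a dyadic interval $I_0\ni t_0$. Shrink $I_0$ so that Sections 3 and 4 apply to every $S\in\mathcal S$. Denote the resulting measures by $\mu_t^S$, and the functions of Proposition \ref{majorant} by $F^S$.

Let $I\subset I_0$ be a dyadic interval of large generation $n$, with right endpoint $\tau$. For $t'\in I$ we have
$$D(\tau)-D(t')\le\max_{S\in\mathcal S}\big(D_S(\tau)-D_S(t')\big).$$
Let $t'$ tend to the left endpoint of $I$. By Proposition \ref{increment} and the continuity of $D$,
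$$dD(I)\le C\sum_{S\in\mathcal S}\mu_\tau^S\{\tau-5\cdot2^{-n}\le f\le\tau\}.$$
For every $t\in I$ we have $\overline t(n)=\tau$, and $\psi_n(t-f)\ge2^n$ on the set in braces. Hence $dD(I)\le C2^{-n}\sum_SF^S(t)$ for almost every $t\in I$. Averaging over $I$ gives
$$dD(I)\le C\int_I\sum_{S\in\mathcal S}F^S(t)\,dt.$$
This holds for all small dyadic intervals in $I_0$, so $dD$ is absolutely continuous on $I_0$.
\end{proof}

\begin{proof}[Proof of Corollary A]
We have $D(3)=0$, $D(t_1)=1/2$ and $D(t)\to1$ as $t\to\infty$. With Theorem A, this gives the formula and the two masses. If $D$ is not constant on $I\subset[t_1,\infty)$, then $\int_ID'>0$. The derivative is finite almost everywhere and vanishes outside $L$, which gives the last assertion.
\end{proof}

\section{The dimension function at the integers}

The identity
\begin{equation}\label{identity}
[0;1,1,a_1,a_2,\dots]+[0;2,a_1,a_2,\dots]=1
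\end{equation}
produces unusually many positions whose value is close to an integer. We use them to enlarge the set of returns. Let $C(n)$ be the set of irrational numbers in $[0,1]$ with all digits at most $n$.

\begin{thmB}
For every integer $N\ge5$ there is $c>0$ such that, for all small $h>0$,
$$D(N+h)-D(N)\ge c\,\frac{h^{D(N)}}{\log(1/h)}.$$
In particular, the right derivative of $D$ at $N$ is $+\infty$.
\end{thmB}

\begin{proof}
Put $s=D(N)$. Since $\{1,2,3\}^\Z\subset\Sigma_5$, we have
$$s\ge HD(C(3))>HD(C(2))>1/2.$$
Apply Section 2 with $t_*=N$. By Lemma \ref{max} there is a block $S$ with $D_S(N)=s$. Let $G=G_N(S)$ and $\A=\A_N(S)$. By Remark \ref{single}, the constructions of Section 3 are available at $t=N$.

\emph{Step 1: leaving and entering the block $S$.} Consider the tree of prefixes of infinite concatenations of returns. Suppose every vertex had at most two children. Relabelling the children by $1$ and $2$, in increasing order, would then inject $G$ into the words in $1$ and $2$ without decreasing sizes. This would give $s\le HD(C(2))$, which is false.

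So there are a word $u$ and digits $e^-<e<e^+$ such that $ue^-$, $ue$ and $ue^+$ are all prefixes. Every concatenation begins with $S^+$, hence so does $u$. Put $u_0=ue$. We claim that all positions of $u_0$ have value less than $N$ in any sequence where $u_0$ is preceded by $S^-$.

Keep the past fixed. The value of a position of $u$ is a monotone function of the continued fraction following $u$. It therefore lies between the values obtained by continuing with concatenations that begin with $ue^-$ and $ue^+$. Both are less than $N$, by the definition of a loop. Also $e^+\le N-1$, so $e\le N-2$ and the last position of $u_0$ has value less than $N$. This proves the claim.

Symmetrically, there is a word $v_0$ ending in $S^-$ whose positions have value less than $N$ whenever it is followed by $S^+$. For $g\in G$, put $\hat g=v_0gu_0$. All positions of $\hat g$, and of its reversal, have value less than $N$ in every context.

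\emph{Step 2: new words.} Read random returns until their concatenation $g$ has size at most $h$. By Lemma \ref{overshoot} and \eqref{cyl}, the resulting words with $|g|\ge h/K$ satisfy $\sum|g|^s\asymp1$, if the constant $K$ is large. Their lengths take $O(\log(1/h))$ values. So there is a family $\mathcal G$ of such words, all of the same length, with
$$\frac{c\,h^s}{\log(1/h)}\le\sum_{g\in\mathcal G}|g|^{2s}\le Ch^s.$$
For $g\in\mathcal G$ define the word
$$w_g=u_0\,e'\,\hat g^*\,1\,1\,(N-1)\,2\,\hat g\,e''\,v_0,\qquad\{e',e''\}=\{1,2\}.$$
By \eqref{identity}, its central digit $N-1$ has value
$$N+[0;2,\hat g,e'',\dots]-[0;2,\hat g,e',\dots].$$
Choose the order of $e'$ and $e''$, according to the parity of $\ell(\hat g)$, so that this value lies in $(N,N+h]$.

In a two-sided concatenation of returns and words $w_g$, every junction has block $S$. By Step 1, every position other than these centres has value less than $N$. So the concatenation lies in $\Sigma_{N+h}$. The centres are recognized as the positions of value greater than $N$, and all the $w_g$ have the same length and the same central position. Hence $\A$ and the $w_g$ generate a free semigroup contained in $\W_{N+h}$.

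\emph{Step 3: the gain in dimension.} We have $|w_g|\asymp|g|^2\asymp h^2$. So $\delta=\sum_{g\in\mathcal G}|w_g|^s$ lies between $ch^s/\log(1/h)$ and $Ch^s$. Let $s'=s+c'\delta$, with $c'$ a small constant. Then $|w_g|^{s'}\ge|w_g|^s/2$ for small $h$.

Let $\varphi$ be the positive eigenfunction of $\mathcal L_{N,s'}$. Its eigenvalue is at least $1-Cc'\delta$, and $\min\varphi\ge c\max\varphi$. Adding the branches $w_g$ gives an operator that sends $\varphi$ to a function at least
$$(1-Cc'\delta+c\delta)\,\varphi.$$
For small $c'$ the factor exceeds $1$. The series of $|w|^{s'}$ over the enlarged semigroup then diverges, and $D(N+h)\ge s+c'\delta$.
\end{proof}

Theorem A shows that, to the right of $t_1$, the measure $dD$ is absolutely continuous with respect to Lebesgue measure restricted to $L$. We do not know whether the two measures are equivalent.

\medskip
\textbf{Question 2.} Is $D'(t)>0$ for Lebesgue almost every $t\in L\cap(t_1,\infty)$?

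\begin{thebibliography}{99}

\bibitem{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang, \emph{Absolutely continuous convolutions and projections of fractal measures}, arXiv:2609.36035.

\bibitem{Bu} Y. Bugeaud, \emph{Sets of exact approximation order by rational numbers II}, Unif. Distrib. Theory \textbf{3} (2008).

\bibitem{CT} C. Carminati and G. Tiozzo, \emph{The local H\"older exponent for the dimension of invariant subsets of the circle}, Ergodic Theory Dynam. Systems \textbf{37} (2017).

\bibitem{CF} T. Cusick and M. Flahive, \emph{The Markoff and Lagrange spectra}, Math. Surveys Monogr. 30, Amer. Math. Soc., 1989.

\bibitem{DW} M. Demers and P. Wright, \emph{Behaviour of the escape rate function in hyperbolic dynamical systems}, Nonlinearity \textbf{25} (2012).

\bibitem{Do} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. \textbf{147} (1998).

\bibitem{Es} C.-G. Esseen, \emph{On the Kolmogorov--Rogozin inequality for the concentration function}, Z. Wahrsch. Verw. Gebiete \textbf{5} (1966).

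\bibitem{He} D. Hensley, \emph{Continued fraction Cantor sets, Hausdorff dimension, and functional analysis}, J. Number Theory \textbf{40} (1992).

\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. \textbf{175} (2012).

\bibitem{JS} X. Jin and T. Sahlsten, \emph{Absolute continuity of projections and dimension conservation for self-similar sets and measures}, arXiv:2609.29301.

\bibitem{Ka} T. Kato, \emph{Perturbation theory for linear operators}, Springer, 1966.

\bibitem{LM} D. Lima and C. G. Moreira, \emph{Phase transitions on the Markov and Lagrange dynamical spectra}, arXiv:1801.04636.

\bibitem{Li} C. Liverani, \emph{Decay of correlations}, Ann. of Math. \textbf{142} (1995).

\bibitem{MMPV} C. Matheus, C. G. Moreira, M. Pollicott and P. Vytnova, \emph{Hausdorff dimension of Gauss--Cantor sets and two applications to classical Lagrange and Markov spectra}, Adv. Math. \textbf{409} (2022).

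\bibitem{Ma} P. Mattila, \emph{Fourier analysis and Hausdorff dimension}, Cambridge Univ. Press, 2015.

\bibitem{MU} R. D. Mauldin and M. Urba\'nski, \emph{Graph directed Markov systems}, Cambridge Univ. Press, 2003.

\bibitem{Mo} C. G. Moreira, \emph{Geometric properties of the Markov and Lagrange spectra}, Ann. of Math. \textbf{188} (2018); arXiv:1612.05782.

\bibitem{MY} C. G. Moreira and J.-C. Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. \textbf{154} (2001).

\bibitem{Ur} M. Urba\'nski, \emph{On Hausdorff dimension of invariant sets for expanding maps of a circle}, Ergodic Theory Dynam. Systems \textbf{6} (1986).

\bibitem{Yo} L.-S. Young, \emph{Statistical properties of dynamical systems with some hyperbolicity}, Ann. of Math. \textbf{147} (1998).

\end{thebibliography}

\end{document}
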